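\documentclass[english]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{A short entropy proof of the spectral gap theorem\\ in simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a short proof of the theorem of Benoist and de Saxcé that algebraic elements generating a dense subgroup of a compact simple Lie group have a spectral gap. The proof rests on elementary entropy inequalities. It uses no sum-product theorem, no product theorem, and no estimate of non-concentration near subgroups.
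\end{abstract}

\section{Introduction}

This paper gives a new route to the spectral gap for random walks on a connected compact simple Lie group $G$. A Borel probability measure $\mu$ on $G$ has a \emph{spectral gap} when convolution by $\mu$, acting on the space $L^2_0(G)$ of functions with zero integral, has spectral radius less than $1$. It is \emph{adapted} when no proper closed subgroup contains its support. It is \emph{almost Diophantine} when there are $C_1,c_2>0$ such that
$$\mu^{*n}\bigl(H^{(e^{-C_1n})}\bigr)\leq e^{-c_2n}$$
for all large $n$ and all proper closed subgroups $H$, where $H^{(r)}$ is the $r$-neighborhood of $H$. We call $\mu$ \emph{weakly Diophantine} when the same bound holds for balls in place of neighborhoods of subgroups (Definition~\ref{weak}). We write $\check\mu$ for the image of $\mu$ under inversion, and $\bar\mu=\frac12(\mu+\check\mu)$.

\begin{theorem}\label{equivalence}
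For a symmetric Borel probability measure $\mu$ on a connected compact simple Lie group, the following are equivalent:
\begin{enumerate}
\item[(i)] $\mu$ has a spectral gap;
\item[(ii)] $\mu$ is almost Diophantine;
\item[(iii)] $\mu$ is adapted and weakly Diophantine.
\end{enumerate}
Without symmetry, (i) still implies (ii), and $\mu$ has a spectral gap if and only if $\bar\mu$ has one.
\end{theorem}

The equivalence of (i) and (ii) is due to Benoist and de Saxcé \cite{BS}; see Remark~\ref{nonsymmetric} about symmetry. As far as we know, the sufficiency of (iii) is new in this generality. That condition is very easy to check for algebraic elements, and so we recover the main theorem of \cite{BS}, which Bourgain and Gamburd \cite{BG1,BG2} had proved for $SU(d)$. No symmetry or finiteness is assumed here.

\begin{theorem}[Benoist--de Saxcé]\label{algebraic}
Let $\mu$ be an adapted probability measure on a connected compact simple Lie group $G$. Suppose that, in some fixed basis of the Lie algebra, $\Ad g$ has algebraic entries for every $g$ in the support of $\mu$. Then $\mu$ has a spectral gap and is almost Diophantine.
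\end{theorem}

The proof in \cite{BS} follows the method of Bourgain and Gamburd. It combines the Balog--Szemerédi--Gowers lemma with de Saxcé's product theorem \cite{S}, which builds on Bourgain's discretized ring theorem \cite{B}. It then rules out concentration near subgroups, using random matrix products over local fields and an effective Nullstellensatz. The extensions in \cite{BISG,HS} also go through a product theorem. Some of these ingredients now have other proofs: see \cite{MO} for the ring theorem, and \cite{BB} and its references for escape from subgroups. We need none of them.

We work with almost invariant probability densities instead of the powers $\mu^{*n}$. If there is no gap, some almost invariant density has abnormally small entropy. Given two independent samples $X,X'$ of it, conditioning $X$ on $X^{-1}X'$ preserves almost invariance and can only lower the entropy. For an extremal density, the loss is therefore negligible. Such a density defines a subadditive length on $G$-valued random variables. Taking commutators of short variables, we find that the density is nearly flat at almost every scale, and this contradicts the smallness of its entropy.

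Several ideas are borrowed. Inequality \eqref{ruzsa} is a form of the entropic Ruzsa triangle inequality \cite{R,T,KM}, and the conditionally independent copies of Lemma~\ref{short} come from Tao's entropic Balog--Szemerédi--Gowers lemma \cite{T}. Testing a penalized extremizer against its own conditionings is the strategy of Gowers, Green, Manners and Tao \cite{GGMT}. Splitting an entropy increment over scales follows Hochman \cite{H}. Commutators add scales as in the Solovay--Kitaev algorithm (compare \cite{V}), and sets of scales are added in work on sum-product such as \cite{B,SG}. The use of the dimension of irreducible representations goes back to Sarnak and Xue \cite{SX}, and the separation of algebraic words to \cite{GJS}.

\paragraph{}
Theorem~\ref{equivalence} is proved in Section~\ref{gap}, and Theorem~\ref{algebraic} in Section~\ref{alg}. Apart from basic representation theory and basic facts on entropy, we quote four classical theorems, due to Jordan, Schnirelmann, Tits and Kesten. Each is stated where it is used.

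\paragraph{}
Simplicity of $G$ means simplicity of its Lie algebra $\g$, whose dimension is denoted by $d$. We use the following notation.
\begin{itemize}
\item[-] Integrals over $G$, densities and $\vol$ refer to the Haar probability measure. Metrics on $G$ are bi-invariant.
\item[-] Both $x\ll y$ and $x=O(y)$ mean $|x|\leq Cy$, and $x\simeq y$ means $x\ll y\ll x$. These constants, like those written $c$ or $C$, depend only on $G$ and on the fixed measures $\mu,\nu$.
\item[-] The letters $h$, $\mathsf H$ and $I$ denote differential entropy, Shannon entropy and mutual information.
\end{itemize}

\section{The spectral gap property}\label{gap}

Fix an invariant scalar product on $\g$, and let $\|\cdot\|$ be the Hilbert--Schmidt norm on $\End\g$. For a function $f$ on $G$, put $(g\cdot f)(x)=f(g^{-1}x)$ and $T_\mu f=\int g\cdot f\,d\mu(g)$. Right translations would give a unitarily equivalent operator.

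\begin{definition}\label{weak}
A probability measure $\nu$ on $G$ is \emph{weakly Diophantine} if there are $C_1,c_2>0$ such that, for all large $n$ and all $x\in G$,
$$\nu^{*n}\bigl(\{g \,:\, \|\Ad g-\Ad x\|\leq e^{-C_1n}\}\bigr)\leq e^{-c_2n}.$$
\end{definition}

Both theorems of the introduction come from one criterion.

\begin{theorem}\label{criterion}
Let $\mu$ be a Borel probability measure on $G$. Suppose that $\bar\mu\geq c\nu$, where $c>0$ and $\nu$ is a symmetric, adapted, weakly Diophantine probability measure. Then $\mu$ has a spectral gap.
\end{theorem}

\begin{remark}\label{nonsymmetric}
In the arXiv version of \cite{BS}, the equivalence of (i) and (ii) is stated for all $\mu$. It is reduced to the symmetric case by asserting that $\mu$ has a gap if and only if $\mu*\check\mu$ does. This reduction is not valid. If $a,b$ are algebraic and generate a dense subgroup, then $\mu=\frac12(\delta_a+\delta_b)$ has a gap, while $\mu*\check\mu$ lives on a cyclic group. What that argument establishes is the symmetric case, and this is how the result is quoted in \cite{Ko}. We do not prove (ii)$\Rightarrow$(i) for non-symmetric $\mu$ either: for such a measure, the hypothesis must be placed on $\bar\mu$ or on $\mu*\check\mu$. Theorem~\ref{algebraic} is not affected.
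\end{remark}

We dispose of the easy implications first.

\begin{proof}[Proof of Theorem~\ref{equivalence}, assuming Theorem~\ref{criterion}]
(i)$\Rightarrow$(ii), for any $\mu$. We claim that $\vol H^{(r)}\ll r$, uniformly over proper closed subgroups $H$. There is a subgroup $H'$ of index $O(1)$ in $H$ that preserves a subspace $0\neq\mathfrak l\neq\g$. If $\dim H>0$, take $H'=H$ and its Lie algebra. If $H$ is finite, use Jordan's theorem: a finite subgroup of $GL_d(\mathbb C)$ has an abelian subgroup of index bounded in terms of $d$. So we may take $\Ad H'$ abelian, and let $\mathfrak l$ be the fixed space of a nontrivial element of $\Ad H'$, or any line if there is no such element.

Let $P$ be the orthogonal projection onto $\mathfrak l$. By simplicity and compactness of the Grassmannians, some unit vector $Y\in\g$ satisfies $\|[\ad Y,P]\|\gg1$. Conjugation by an element of $H'^{(r)}$ moves $P$ by $O(r)$. Hence $\gg 1/r$ of the translates $\exp(tY)H'^{(r)}$ are disjoint, and the claim follows.

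Suppose now that $T_\mu^n$ has norm at most $e^{-cn}$ on $L^2_0(G)$ for large $n$. With $B=B(1,r)$, we have
$$\mu^{*n}(H^{(r)})\vol B\leq\langle T_\mu^n\one_B,\one_{H^{(2r)}}\rangle\leq\vol B\,\vol H^{(2r)}+e^{-cn}(\vol B)^{1/2}.$$
Taking $r=e^{-cn/d}$ gives (ii).

(ii)$\Rightarrow$(iii). Here we use (ii) only for connected subgroups. Every $x$ lies in a maximal torus, and maximal tori contain the center, so $\mu$ is weakly Diophantine. If $\mu$ were carried by a proper closed subgroup $H$, symmetry and the Cauchy--Schwarz inequality would give $\mu^{*2n}(H^\circ)\geq[H:H^\circ]^{-1}$ for all $n$. So $\mu$ is adapted.

(iii)$\Rightarrow$(i) is Theorem~\ref{criterion} with $\nu=\mu$.

Finally let $\mu$ be arbitrary. If $\bar\mu$ has a gap, it satisfies (iii), and Theorem~\ref{criterion} applies with $\nu=\bar\mu$. If it has none, there are unit vectors $\xi\in L_0^2(G)$ with $\operatorname{Re}\langle T_\mu\xi,\xi\rangle\to\pm1$. Then $\|T_\mu\xi\mp\xi\|_2\to0$, so $\mu$ has no gap.
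\end{proof}

\subsection{Almost invariant densities}

Until \S\ref{end}, we assume that $G$ has trivial center and identify $G$ and $\g$ with their images in $\End\g\simeq\mathbb R^{d^2}$. The distance $\|x-y\|$ is bi-invariant and comparable to the Riemannian one. We set $|x|=\|x-1\|$. We fix a symmetric, adapted, weakly Diophantine measure $\nu$.

A \emph{density} is a smooth, strictly positive function on $G$ with integral $1$. For a density $f$, let
$$h(f)=-\int f\log f\leq0,\qquad V(f)=\|\nabla f\|_1,\qquad \Delta(f)=\int\|g\cdot f-f\|_1\,d\nu(g).$$
Our goal is the following statement.

\begin{proposition}\label{main}
Let $f_j$ be densities and $L_j\to\infty$ integers such that $\Delta(f_j)\to0$ and $V(f_j)\leq2^{L_j}$. Then $h(f_j)=o(L_j)$.
\end{proposition}

We need two facts from calculus. Let $Y$ be a random vector in the unit ball of $\g$ whose law is smooth and radial. For $0<r\leq1$, the law $Q_r$ of $\exp(rY)$ is a smooth central function, and its derivatives of order $k\leq2$ have $L^1$-norm $O(r^{-k})$. Put $f_r=Q_r*f=f*Q_r$. Smoothing commutes with translations and contracts $L^1$-norms, and
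\begin{equation}\label{lipschitz}
V(f_r)\ll\min(V(f),1/r),\qquad \|x\cdot f_r-y\cdot f_r\|_1\ll\|x-y\|/r.
\end{equation}

\begin{lemma}\label{gradient}
Every density satisfies
$$-h(f)\leq O(1)+\int_0^1V(f_r)\,dr\ll1+\log(1+V(f)).$$
\end{lemma}
\begin{proof}
Let $X$ have density $f$ and be independent of $Y$. Then $X_r=\exp(rY)X$ has density $f_r$, and $h(f_r)=-\E\log f_r(X_r)$. Differentiate in $r$. The term coming from $f_r$ is $-\int\partial_rf_r=0$. Since $X_r$ moves at speed at most $1$, the term coming from $X_r$ is bounded by $\E\|\nabla\log f_r(X_r)\|=V(f_r)$. Integrate, using $h(f_1)\geq-\log\|Q_1\|_\infty$ and \eqref{lipschitz}.
\end{proof}

The next lemma is where simplicity enters. Write $y^\beta=\beta y\beta^{-1}$, and note that
\begin{equation}\label{upper}
|xyx^{-1}y^{-1}|=\|xy-yx\|\leq2|x||y|.
\end{equation}

\begin{lemma}\label{net}
There is $\rho>0$ such that, for every $\rho$-dense set $F\subset G$ and all $x,y\in G$:
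\begin{enumerate}
\item[(a)] some $\beta\in F$ satisfies $\|xy^\beta-y^\beta x\|\gg|x||y|$;
\item[(b)] for every density $f$ and $0<r\leq1$, some $\gamma\in F$ satisfies
$$\|x\gamma\cdot f_r-y\gamma\cdot f_r\|_1\geq c\|x-y\|V(f_r)-C\|x-y\|^2r^{-2}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The matrices $(x-1)/|x|$, $x\neq1$, together with the unit vectors of $\g$, form a compact set $\mathcal K$. Suppose that $\xi\in\mathcal K$ commutes with all conjugates of some $\zeta\in\mathcal K$. Then the centralizer of $\xi$ in $G$ contains a nontrivial conjugacy class, so it equals $G$. This is impossible, as the center is trivial. By compactness, $\max_{g\in G}\|[\xi,g\zeta g^{-1}]\|\gg1$. The norm is $O(1)$-Lipschitz in $g$, so the bound persists on $F$ if $\rho$ is small.

(b) Write $y^{-1}x=\exp v$ with $\|v\|\simeq\|x-y\|$, and put $v_\gamma=\gamma^{-1}v\gamma$. By Taylor's formula, the left-hand side equals
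$$\|\exp(v_\gamma)\cdot f_r-f_r\|_1=\|\partial_{v_\gamma}f_r\|_1+O(\|v\|^2r^{-2}),$$
where $\partial_w$ is the derivative along the right-invariant field $w$. Since $\Ad$ is irreducible, $\int_G|\langle v_\gamma,w\rangle|\,d\gamma\gg\|v\|\|w\|$ for all $w\in\g$. So the average of $\|\partial_{v_\gamma}f_r\|_1$ over $\gamma\in G$ is $\gg\|v\|V(f_r)$. This function of $\gamma$ is $O(\|v\|V(f_r))$-Lipschitz, and we conclude as in (a).
\end{proof}

\subsection{A length for random variables}

Fix a density $f$. The \emph{length} of a $G$-valued random variable $A$ is
$$\ell(A)=h(X^{-1}AX')-h(f),$$
where $X,X'$ have density $f$ and $X,X',A$ are independent. An element of $G$ is viewed as a constant random variable; note that $\ell(1)$ need not vanish. Inversion preserves entropy and conditioning lowers it, so
\begin{equation}\label{basic}
\ell(A)=\ell(A^{-1})\geq h(AX)-h(f)\geq0,\qquad \int\ell(a)\,\mathbb P(A\in da)\leq\ell(A).
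\end{equation}

\begin{lemma}\label{subadditive}
Whatever the joint law of $A$ and $B$, one has $\ell(AB)\leq\ell(A)+\ell(B)$.
\end{lemma}
\begin{proof}
Let $Z$ be any variable whose conditional laws given $(A,B)$ are densities, and take $X,X'$ independent of $(A,B,Z)$. Put $P=X^{-1}AZ$ and $P'=Z^{-1}BX'$. The map $(p,p')\mapsto(pp',p)$ preserves Haar measure, so
$$h(P)+h(P')\geq h(P,P')=h(PP')+h(P\mid PP')\geq h(PP')+h(P\mid X,X',A,B).$$
In other words,
\begin{equation}\label{ruzsa}
h(X^{-1}ABX')+h(Z\mid A,B)\leq h(X^{-1}AZ)+h(Z^{-1}BX').
\end{equation}
Now take $Z$ of density $f$, independent of $(A,B)$.
\end{proof}

Let $U=X^{-1}X'$. Given $U=u$, the variable $X$ has a density $f^u(x)$ proportional to $f(x)f(xu)$. We have
\begin{equation}\label{conditioning}
\E\,h(f^U)=h(f)-\ell(1),\qquad \E\,\Delta(f^U)\leq2\Delta(f),\qquad \E\,V(f^U)\leq2V(f).
\end{equation}
Indeed, $h(X\mid U)=2h(f)-h(U)$ gives the first formula, which says that $I(X;U)=\ell(1)$. The second holds because $U$ is unchanged when $X$ and $X'$ are both multiplied on the left by $g$, so that
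$$\E\|g\cdot f^U-f^U\|_1=\|(g\cdot f)\otimes(g\cdot f)-f\otimes f\|_1\leq2\|g\cdot f-f\|_1.$$
The third is the Leibniz rule.

\begin{lemma}\label{short}
There is a random variable $W$ with $\ell(W)\leq3\ell(1)$ whose law is a density $p$ with $\Delta(p)\leq2\Delta(f)$.
\end{lemma}
\begin{proof}
Given $U$, draw $X_1,X_2$ independently with density $f^U$, and set $W=X_1X_2^{-1}$. Its law is an average of right translates of the $f^U$, so \eqref{conditioning} gives the bound on $\Delta(p)$.

Put $Z=X_2U$. Each pair $(X_i,X_iU)$ has the law of $(X,X')$. So $Z$ and $WZ=X_1U$ both have density $f$, and \eqref{ruzsa} with $A=W$, $B=1$ gives
$$\ell(W)\leq2\ell(1)+I(W;Z).$$
Since $Z$ is independent of $X_2$, and $X_1,X_2$ are independent given $U$,
$$I(W;Z)\leq I(W;Z\mid X_2)=I(X_1;U\mid X_2)\leq I(X_1;U)=\ell(1).\qedhere$$
\end{proof}

We now make $\ell(1)$ small by an extremal choice of $f$. From here on, we often drop the index $j$; limits and the symbol $o(\cdot)$ refer to $j\to\infty$.

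\begin{lemma}\label{extremal}
Let $f_j,L_j$ be as in Proposition~\ref{main}, and suppose that $-h(f_j)\geq\alpha L_j$ for a fixed $\alpha>0$. Then, for large $j$, there are densities $f$ with
$$\Delta(f)\to0,\qquad V(f)\leq2^{2L},\qquad -h(f)\geq\alpha L/2,\qquad \ell(1)=o(L),$$
where $\ell$ is the length attached to $f$.
\end{lemma}
\begin{proof}
Put $\epsilon=\Delta(f_j)+1/L$ and $\tau=L/\sqrt{\log(1/\epsilon)}$, so that $\tau\to\infty$ and $\tau=o(L)$. For a density $p$, define
$$\Lambda(p)=1+\epsilon^{-1}\Delta(p)+2^{-L}V(p),\qquad J(p)=-h(p)-\tau\log\Lambda(p).$$
By Lemma~\ref{gradient}, $J(p)\leq CL-\frac\tau2\log\Lambda(p)$ for large $j$. So we can choose $f$ with $J(f)\geq\sup J-1$.

Since $\Lambda(f_j)\leq3$, we have $J(f)\geq\alpha L/2$ for large $j$. It follows that $-h(f)\geq\alpha L/2$ and $\log\Lambda(f)\leq2C\sqrt{\log(1/\epsilon)}$. Thus $\Lambda(f)\leq\epsilon^{-1/2}\leq\sqrt L$, which gives the bounds on $\Delta(f)$ and $V(f)$. Finally, by \eqref{conditioning} and concavity of the logarithm,
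$$J(f)+1\geq\E\,J(f^U)\geq J(f)+\ell(1)-\tau\log2.\qedhere$$
\end{proof}

\subsection{Branching at many scales}

Let $W$ be a random element of $G$. For $t\geq0$, denote by $[W]_t$ the dyadic cube of side $2^{-t}$ in $\mathbb R^{d^2}$ that contains $W$. Let $W'_t$ be a copy of $W$ that lies in the same cube and is conditionally independent of $W$ given $[W]_t$. The number
$$b_t=2^t\,\E\|W-W_t'\|\in[0,d]$$
measures how much $W$ branches at scale $2^{-t}$. The next lemma is our only use of the Diophantine hypothesis.

\begin{lemma}\label{branching}
There are $\epsilon_0,c_0>0$ such that, if $W$ has a density $p$ with $\Delta(p)\leq\epsilon_0$, then $\sum_{t<k}b_t\geq c_0k-O(1)$ for all $k\geq1$.
\end{lemma}
\begin{proof}
Let $C_1,c_2$ be the Diophantine constants of $\nu$, and define $\epsilon_0$ by $1-3\sqrt{\epsilon_0}=e^{-c_2/2}$. We first bound $\mathsf H_k=\mathsf H([W]_k)$ from below.

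Let $\Omega\subset G$ be the union of the cubes of level $k$ with probability at least $e^{-\mathsf H_k/\epsilon_0}$. There are at most $e^{\mathsf H_k/\epsilon_0}$ such cubes, and $\mathbb P(W\notin\Omega)\leq\epsilon_0$ by Markov's inequality. Put $\psi=\one_\Omega\sqrt p$. Since $\|g\cdot\sqrt p-\sqrt p\|_2^2\leq\|g\cdot p-p\|_1$ and $\|\psi-\sqrt p\|_2\leq\sqrt{\epsilon_0}$, we have $\langle T_\nu\psi,\psi\rangle\geq e^{-c_2/2}$.

Let $k$ be large, and let $n$ be the largest even integer with $e^{-C_1n}\geq d2^{-k}$. Then
$$e^{-c_2n/2}\leq\langle T_\nu^n\psi,\psi\rangle\leq\sup_{x\in G}\nu^{*n}(\Omega x^{-1})\leq e^{\mathsf H_k/\epsilon_0}e^{-c_2n}.$$
The first inequality follows from the spectral theorem and Jensen's inequality. The second follows from the symmetry of $\nu$ and the bound $2\psi(x)\psi(y)\leq\psi(x)^2\one_\Omega(y)+\psi(y)^2\one_\Omega(x)$. The third is Definition~\ref{weak}. Hence $\mathsf H_k\geq ck-O(1)$ for all $k$.

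Next, fix $K\geq1$. Label the cubes of level $t+K$ by $\mathbb Z^{d^2}$, and let $\xi$ be the difference between the labels of $W$ and $W'_t$. Comparing the law of $\xi$ with the weights $e^{-\|\xi\|}$ gives $\mathsf H(\xi)\leq\E\|\xi\|+O(1)$. So, by conditional independence,
$$\mathsf H_{t+K}-\mathsf H_t=\mathsf H\bigl([W]_{t+K}\bigm|[W]_t,W'_t\bigr)\leq\mathsf H(\xi)\leq2^Kb_t+O(1),$$
with a constant independent of $K$. Summing over the multiples $t<k$ of $K$, we obtain
$$ck\leq O(1+k/K)+2^K\sum_{t<k}b_t.$$
It remains to take for $K$ a large constant.
\end{proof}

\subsection{From short variables to large entropy}

\begin{proof}[Proof of Proposition~\ref{main}]
Suppose that the conclusion fails. Pass to a subsequence, apply Lemma~\ref{extremal}, and rename $2L$ as $L$. We obtain densities $f$ with
$$\Delta(f)\to0,\qquad V(f)\leq2^L,\qquad \ell(1)=o(L),\qquad \liminf\,(-h(f)/L)>0.$$
Let $W$ be given by Lemma~\ref{short}; Lemma~\ref{branching} applies to it for large $j$. Choose $\tau=o(L)$ with $\ell(W)=o(\tau)$, and put $E=\{g\in G:\ell(g)\leq\tau\}$. By \eqref{basic} and Markov's inequality, $\mathbb P(W\in E)\to1$.

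Every weak limit of the laws of $W$ is invariant under the support of $\nu$, so it is the Haar measure. Hence, for large $j$, the set $E$ contains a $\rho$-dense set $F$ of cardinality $O(1)$, with $\rho$ small and as in Lemma~\ref{net}.

\medskip\noindent
\underline{First step:} \emph{for every integer $s\geq1$, there is $z_s\in G$ with $|z_s|\simeq2^{-s}$ and $\ell(z_s)\ll\tau$.}

Let $\Sigma=\{1\}\cup\{t\geq1:b_t\geq c_0/2\}$. We can take $z_1$ in $F$. For any other $t\in\Sigma$, the event $\|W-W_t'\|\geq c_02^{-t}/4$ has probability at least $c_0/4d$. On the other hand, $W$ and $W'_t$ both lie in $E$ with probability $1-o(1)$, uniformly in $t$. So there are $a,a'\in E$ with $\|a-a'\|\simeq2^{-t}$, and we take $z_t=a^{-1}a'$.

By Lemma~\ref{branching}, and because $1\in\Sigma$, there is a constant $\sigma>0$ such that $\Sigma$ has at least $\sigma k$ elements in $[1,k]$ for every $k\geq1$. Schnirelmann's theorem \cite[Chapter~7]{N} states that every positive integer is then a sum of at most $m$ elements of $\Sigma$, where $m$ depends only on $\sigma$.

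Given $z_s$ and $z_t$, Lemma~\ref{net}(a) and \eqref{upper} provide $\beta\in F$ such that the commutator $z$ of $z_s$ and $z_t^\beta$ satisfies $|z|\simeq|z_s||z_t|$. By Lemma~\ref{subadditive}, $\ell(z)\leq2\ell(z_s)+2\ell(z_t)+4\tau$. Fewer than $m$ such operations reach any given scale.

\medskip\noindent
\underline{Second step:} \emph{for $k\geq0$, let $\theta_k=\sup\{rV(f_r):2^{-k-1}\leq r\leq2^{-k}\}$. Then, uniformly in $s\geq0$,}
\begin{equation}\label{shift}
\sum_{0\leq t<L}b_t\,\theta_{s+t}=o(L).
\end{equation}

Fix an integer $K\geq1$; the implied constants below do not depend on it. Let $z=z_{s+K}$, and consider the $O(1)$ maps
$$\Phi(a)=a\,z^\beta a^{-1}\gamma,\qquad \beta,\gamma\in F.$$
Each is $O(2^{-s-K})$-Lipschitz, and $\ell(\Phi(W))\ll\tau$ by Lemma~\ref{subadditive}. For each $\Phi$, define a martingale of random densities by
$$m_t=\E\bigl[\Phi(W)\cdot f\bigm|[W]_t\bigr].$$
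Pinsker's inequality and the martingale property give
$$\tfrac12\E\|m_{t+1}-m_t\|_1^2\leq\E\int m_{t+1}\log\frac{m_{t+1}}{m_t}=\E\,h(m_t)-\E\,h(m_{t+1}).$$
By concavity of entropy and \eqref{basic}, the sum of the right-hand sides over all $t$ is at most $h(\Phi(W)X)-h(f)\leq\ell(\Phi(W))\ll\tau$. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{martingale}
\sum_{t<L}\E\|m_{t+K}-m_t\|_1\ll K\sqrt{(L+K)\tau}.
\end{equation}

Let $2^{-s-t-1}\leq r\leq2^{-s-t}$. We estimate in two ways the quantity
$$D=\sum_\Phi\E\,\|\Phi(W)\cdot f_r-\Phi(W'_t)\cdot f_r\|_1.$$
On a cube of level $t+K$, the map $\Phi$ varies by $O(2^{-2K}r)$. So, by \eqref{lipschitz}, $\Phi(W)\cdot f_r$ is within $O(2^{-2K})$ of $(m_{t+K})_r$ in $L^1$. The latter is within $\|m_{t+K}-m_t\|_1$ of $(m_t)_r$. The same holds for $W'_t$, with the same $m_t$. Therefore
$$D\ll2^{-2K}+\sum_\Phi\E\|m_{t+K}-m_t\|_1.$$

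For a lower bound, let $a,a'$ lie in one cube of level $t$. By Lemma~\ref{net}(a), applied to $a'^{-1}a$ and $z$, there is $\beta\in F$ with
$$\|az^\beta a^{-1}-a'z^\beta a'^{-1}\|\simeq|z|\,\|a-a'\|\simeq2^{-K}r\cdot2^t\|a-a'\|.$$
Lemma~\ref{net}(b) then provides $\gamma\in F$ such that the corresponding $\Phi$ satisfies
$$\|\Phi(a)\cdot f_r-\Phi(a')\cdot f_r\|_1\geq c\,2^{-K}\cdot2^t\|a-a'\|\cdot rV(f_r)-C2^{-2K}.$$
Taking expectations, we get $D\geq c\,2^{-K}b_t\,rV(f_r)-C2^{-2K}$.

Compare the two bounds, take the supremum over $r$, and sum over $t$ using \eqref{martingale}:
$$\sum_{t<L}b_t\,\theta_{s+t}\ll2^{-K}L+K2^K\sqrt{(L+K)\tau}.$$
Since $\tau=o(L)$ and $K$ is arbitrary, this proves \eqref{shift}.

\medskip\noindent
\underline{Third step:} \emph{averaging over $s$.}

Sum \eqref{shift} over $0\leq s<L$, and keep the terms with $k=s+t<L$. This gives
$$\sum_{k<L}\theta_k\sum_{t\leq k}b_t=o(L^2).$$
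The $\theta_k$ are bounded by \eqref{lipschitz}. So Lemma~\ref{branching} gives $\sum_{k<L}k\theta_k=o(L^2)$, and hence $\sum_{k<L}\theta_k=o(L)$. By Lemma~\ref{gradient} and \eqref{lipschitz},
$$-h(f)\ll1+2^{-L}V(f)+\sum_{k<L}\theta_k=o(L).$$
This contradicts the choice of $f$.
\end{proof}

\subsection{From large entropy to the spectral gap}\label{end}

We now allow $G$ to have a center again.

\begin{proof}[Proof of Theorem~\ref{criterion}]
Suppose that $T_\mu$ has spectral radius $1$ on $L_0^2(G)$. A spectral value $\omega$ of modulus $1$ lies on the boundary of the spectrum, so it is an approximate eigenvalue. Hence $1$ is in the spectrum of $\frac12(\bar\omega T_\mu+\omega T_\mu^*)$. By the Peter--Weyl theorem, there is a sequence of nontrivial irreducible unitary representations $\pi$ and unit vectors $v$ such that
$$\frac12\int\bigl(\bar\omega\,\pi(g)+\omega\,\pi(g^{-1})\bigr)v\,d\mu(g)=(1-\epsilon)v,\qquad\epsilon\to0.$$
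If $\epsilon=0$, then $\pi(g)v=\omega v$ on the support of $\mu$. As $\mu$ is adapted, $\pi$ would be a nontrivial character, and $G$ has none. So $\epsilon>0$. There are finitely many irreducible representations in each dimension, so $N=\dim\pi\to\infty$.

The function $\varphi(x)=|\langle v,\pi(x)v\rangle|$ is invariant under the center, and we regard it as a function on $\Ad G$. Put
$$\psi=\varphi^{2d}/\|\varphi^{2d}\|_2,\qquad f=\tfrac12(1+\psi^2).$$
Then $f$ is a density on $\Ad G$. The eigenvector equation gives $T_{\bar\mu}\varphi\geq(1-\epsilon)\varphi$ pointwise, and Jensen's inequality gives $T_{\bar\mu}\psi\geq(1-\epsilon)^{2d}\psi$. Thus $\int\|g\cdot\psi-\psi\|_2^2\,d\bar\mu(g)\to0$. Since $\|g\cdot f-f\|_1\leq\|g\cdot\psi-\psi\|_2$ and $c\nu\leq\bar\mu$, we get $\Delta(f)\to0$.

By the representation theory of $\mathfrak{sl}_2$, the weights of $\pi$ have absolute value less than $N$ on every coroot. So $\varphi$ is $O(N)$-Lipschitz. As $\varphi\leq\varphi(1)=1$, it follows that
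$$\int\varphi^{4d}\gg N^{-d}\qquad\text{and}\qquad V(f)\ll N^{d+1}.$$
Schur's relation $\int\varphi^2=1/N$ shows that $\Omega=\{\varphi>N^{-1/3}\}$ has volume at most $N^{-1/3}$. Outside $\Omega$ we have $\psi^2\ll N^{-d/3}$, so $\int_\Omega f\geq1/3$ for large $N$. Jensen's inequality on $\Omega$ and on its complement gives
$$-h(f)\geq\tfrac19\log N-\log2.$$
This contradicts Proposition~\ref{main}, applied to the image of $\nu$ in $\Ad G$ with $L=\lceil(d+2)\log_2N\rceil$.
\end{proof}

\section{Measures supported on algebraic elements}\label{alg}

Fix the basis of $\g$ from Theorem~\ref{algebraic}, and call $g$ \emph{algebraic} when $\Ad g$ has algebraic entries in it. Only balls remain to be considered, and for them the classical argument of \cite{GJS,BG1} suffices. We use two theorems.
\begin{itemize}
\item[-] Tits \cite{Ti}: a subgroup of $GL_d(\mathbb C)$ that is not virtually solvable contains a non-abelian free group. This applies to every dense subgroup of $\Ad G$.
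\item[-] Kesten \cite{K}: if the support of a symmetric probability measure $\nu$ generates a countable non-amenable group $\Gamma$, then $\nu$ acts on $\ell^2(\Gamma)$ with norm less than $1$. In particular, $\sup_\gamma\nu^{*n}(\{\gamma\})$ decays exponentially.
\end{itemize}

\begin{proposition}\label{liouville}
Let $S$ be a finite symmetric set of algebraic elements generating a dense subgroup of $G$. Then the uniform measure $\nu$ on $S$ is weakly Diophantine.
\end{proposition}
\begin{proof}
The entries of the matrices $\Ad s$, $s\in S$, lie in a number field, say of degree $D$. Choose an integer $q\geq1$ such that the entries of each $q\Ad s$ are algebraic integers. Choose $M\geq1$ bounding the operator norms of all Galois conjugates of these matrices.

Let $g,g'\in S^n$ with $\Ad g\neq\Ad g'$. Some entry of $q^n(\Ad g-\Ad g')$ is a nonzero algebraic integer whose conjugates have modulus at most $2M^n$. Its norm is a nonzero integer, so its modulus is at least $(2M^n)^{-D}$. Hence, for $C_1$ large, a ball of radius $e^{-C_1n}$ contains at most one point of $\Ad(S^n)$. By the theorems of Tits and Kesten, the mass of that point is at most $e^{-c_2n}$ for some $c_2>0$.
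\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
There are only countably many algebraic elements. So $\mu$ is atomic, and its atoms generate a dense subgroup. By Tits's theorem, some finite set of atoms generates an infinite group.

Choose a finite set $S_0$ of atoms such that $H=\overline{\langle S_0\rangle}$ has the largest possible dimension, which is positive. Adding one more atom to $S_0$ does not change the identity component of $H$. So every atom normalizes the Lie algebra of $H$, which is therefore a nonzero ideal. Thus $H=G$.

The uniform measure $\nu$ on $S_0\cup S_0^{-1}$ is symmetric and adapted, and $\bar\mu\geq c\nu$ for some $c>0$. By Proposition~\ref{liouville} and Theorem~\ref{criterion}, $\mu$ has a spectral gap. By the implication (i)$\Rightarrow$(ii) of Theorem~\ref{equivalence}, it is almost Diophantine.
\end{proof}

\end{document}
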